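\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Arbitrary sequences in short progressions]{Distribution of arbitrary sequences in short progressions modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an arbitrary bounded function on $\F_p$ is, for almost every $d$, evenly distributed along every arithmetic progression of difference $d$ and length $p^{4/9+\varepsilon}$. The second moment method of Alon and Peres stops at length $p^{1/2}$. It follows that a set of residues containing a progression of length $p^{4/9+\varepsilon}$ with every difference has $(1-o(1))p$ elements. This settles a problem of Alon--Peres and Green--Ruzsa in a range below the square root. We also deduce that almost all dilates of a dense set of residues have no gap of length $p^{4/9+\varepsilon}$. The main ingredients are a shift of Vinogradov--Burgess type and a bound for the four-point correlations of an arbitrary superposition of progressions with distinct differences.
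\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime. Denote by $F(k,p)$ the least cardinality of a subset of $\F_p$ which contains, for every $d\neq 0$, a $k$-term arithmetic progression of difference $d$. A problem going back to Alon and Peres \cite{AP}, and made explicit by Green and Ruzsa \cite[end of \S 3]{GR}, asks whether for each fixed $0<\eta<1$ one has
\begin{equation}\label{goal}
F(\lceil p^{\eta}\rceil,p)\geq p/2
\end{equation}
for all large $p$. As is explained in \cite{GR}, the truth of \eqref{goal} for every $\eta$ would imply the Kakeya conjecture in all dimensions.

Alon and Peres showed by a second moment argument that every non-empty $A\subset\F_p$ has a dilate $tA$ whose gaps all have length $O(p|A|^{-1/2})$. Passing to complements, this gives \eqref{goal} for $\eta>1/2$. For $\eta<1/2$ the known lower bounds miss \eqref{goal} by a power of $p$. The sums-differences inequalities of Katz and Tao \cite{KT} lead to about $p^{0.59}$. The method of Konyagin, Ruzsa and Schlag \cite{KRS} and of Knudsen \cite{Kn} leads to $p^{1/2+\eta-\varepsilon}$ (see Lemma \ref{load} below). To our knowledge \eqref{goal} has not been established for any $\eta<1/2$.

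There are two reasons why the exponent $1/2$ is a barrier. First, when $\eta<1/2$ most pairs of residues do not lie in a common one of the chosen progressions, so counting pairs cannot show that the union is large. Second, the group $\F_\ell^2$ has subsets of density $1/2+o(1)$ containing a line in every direction \cite{MT}. Thus in a general group, progressions whose length is the square root of the order need not fill the group.

Our first result crosses this barrier.

\begin{corollary}\label{cor:kakeya}
Let $\varepsilon>0$. For every prime $p$ and every integer $1\leq k<p$ we have
$$
F(k,p)\geq p-O_\varepsilon\bigl(p^{13/9+\varepsilon}k^{-1}\bigr).
$$
In particular \eqref{goal} holds for every $\eta>4/9$, even with $(1-o(1))p$ in place of $p/2$.
\end{corollary}

The range $\eta\leq 4/9$ remains open. Within our range the conclusion can be sharpened to an asymptotic formula, valid in all intervals at once for almost all dilates.

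\begin{corollary}\label{cor:dilates}
Let $\varepsilon>0$. Let $A\subset\F_p$ have $\alpha p>0$ elements, and let $R$ be an integer with $\alpha^{-1}p^{4/9+\varepsilon}\leq R<p$. Then, for all $t\in\F_p^\times$ with $O_\varepsilon(p^{1-\varepsilon/5})$ exceptions, every set $I$ of $R$ consecutive residues satisfies
$$
\bigl|\,|tA\cap I|-\alpha R\,\bigr|\leq p^{-\varepsilon/5}\alpha R.
$$
\end{corollary}

For instance, if $|A|\geq p/3$ then almost every dilate of $A$ meets every interval of length $p^{0.45}$. In general the largest gap of a typical dilate is $O(p^{13/9+\varepsilon}|A|^{-1})$. This is smaller than the bound of Alon and Peres once $|A|>p^{8/9+3\varepsilon}$.

Koml\'os asked how evenly a given set of $N$ integers can be spread modulo one by a dilation. The bound of \cite{KRS} for the largest gap is $O(N^{-1/2})$. By reduction modulo a suitable prime we lower it for all sets whose elements are at most $\exp(N^{1/8-\varepsilon})$ in size.

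\begin{corollary}\label{cor:komlos}
Let $\varepsilon>0$ and $N,X\geq 2$. For any distinct integers $x_1,\dots,x_N\in[-X,X]$ there is a rational number $\gamma$ such that the gaps between the points $\gamma x_i$ in $\mathbb R/\mathbb Z$ all have length
$$
\ll_\varepsilon N^{-5/9+\varepsilon}(\log X)^{4/9+\varepsilon}.
$$
\end{corollary}

\subsection{Statement of the main inequality}
The three corollaries come from a single maximal inequality. For $f:\F_p\to\mathbb C$ we use the normalized norms
$$
\|f\|_r=\Bigl(\frac1p\sum_{x\in\F_p}|f(x)|^r\Bigr)^{1/r},\qquad \|f\|_\infty=\max_x|f(x)|.
$$
For each difference we take the progression of length $R$ on which $f$ is worst distributed, and we then average over the difference:
$$
\Delta(f,R):=\frac1{p-1}\sum_{d\in\F_p^\times}\ \max_{a\in\F_p}\ \Bigl|\sum_{1\leq i\leq R}f(a+id)-\frac Rp\sum_{x\in\F_p}f(x)\Bigr|.
$$

\begin{theorem}\label{main}
Let $\varepsilon>0$. For every prime $p$, every integer $R$ with $p^{4/9}\leq R<p$, and every $f:\F_p\to\mathbb C$, we have
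$$
\Delta(f,R)\ll_\varepsilon p^{\varepsilon}\bigl(R^{1/2}p^{2/9}\|f\|_2+\|f\|_\infty\bigr).
$$
\end{theorem}

A point mass shows that the term $\|f\|_\infty$ cannot be omitted. When $f$ is a non-principal Dirichlet character, the maximum over $a$ is independent of $d$, and we get the bound $R^{1/2}p^{2/9+\varepsilon}$ for every character sum of length $R$. Burgess \cite{Bu} obtained the exponent $3/16$ in place of $2/9$ by using Weil's theorem. Theorem \ref{main} says that an inequality of this shape holds, on average over $d$, for every bounded function.

We now describe the proof. Choose a progression $P_d$ for each $d$. By duality we have to show that a signed superposition $\mu$ of the $P_d$ is small. We first remove the points which lie on very many $P_d$, using the idea of \cite{KRS} and \cite{Kn}. The remaining function $g$ is then tested against the same progressions that produced it.

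Next we cover each $P_d$ by progressions of the much smaller length $L\approx p^{1/9}$. This is the shift used by Vinogradov and Burgess for character sums. We apply the Cauchy--Schwarz inequality and open the square, as in Linnik's dispersion method. Because the short progressions are essentially distinct, this gains a factor $L^{1/2}$ in the bound for $\|g\|_2^2$, provided that the four-point correlations of $g$ are small.

For an arbitrary function these correlations need not be small, and in Burgess's argument this is where Weil's theorem enters. The main point of this paper is that for a superposition of progressions with distinct differences they are automatically small. We prove this in \S\ref{sec:W}. Differencing as in Gowers's work on four-term progressions \cite{Go} leads to a kernel whose Fourier coefficients are bounded in $\ell^1$ on average. The unknown starting points of the $P_d$ then appear only in phases, which we discard. What is left is controlled by the divisor bound.

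\section{Conventions and lemmas}

\subsection{Conventions}
We may assume that $p$ is large. Throughout, $R$ is an integer with $1\leq R<p$, and
$$
H:=p/R.
$$
The notation $Y\prec Z$ means that for every $\varepsilon>0$ we have $|Y|\leq C_\varepsilon p^\varepsilon Z$, with $C_\varepsilon$ depending only on $\varepsilon$. A non-zero integer of size $p^{O(1)}$ therefore has $\prec1$ divisors.

We write $\E_x$ for the average over $x\in\F_p$ and $\E^*_d$ for the average over $d\in\F_p^\times$. We put $e(\beta)=\exp(2\pi i\beta)$, $e_p(x)=e(x/p)$ and
$$
\widehat f(\xi)=\E_xf(x)e_p(-\xi x),
$$
so that $\sum_\xi|\widehat f(\xi)|^2=\|f\|_2^2$. For real $\beta$, the symbol $\|\beta\|$ is the distance to the nearest integer. For $z\in\F_p$ and any set $I$ of at most $R$ consecutive integers,
\begin{equation}\label{geom}
\Bigl|\sum_{i\in I}e_p(iz)\Bigr|\leq\omega(z):=\min\bigl(R,\|z/p\|^{-1}\bigr).
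\end{equation}
Finally $(a_d)_{d\in\F_p^\times}$ is an arbitrary family of residues, and
$$
P_d:=\{a_d+id:\ 1\leq i\leq R\}.
$$
All estimates are uniform in this family.

\subsection{Lemmas}
We begin with two averages of $\omega$.

\begin{lemma}\label{divisor}
For every $z\in\F_p^\times$ we have
$$
\E^*_d\,\omega(zd)\prec1\qquad\text{and}\qquad\sum_{0<|k|<R}\omega(zk^{-1})\prec R.
$$
\end{lemma}

\begin{proof}
The first average is $\ll\sum_{0<w<p/2}w^{-1}\ll\log p$.

In the second sum, represent $zk^{-1}$ by an integer $w$ with $0<|w|<p/2$. Let $H\leq Y\leq p$. If $|w|\leq Y$, then $kw$ is a non-zero integer of size at most $RY$ which is congruent to $z$. There are $O(1+RY/p)=O(Y/H)$ such integers, and each arises from $\prec1$ values of $k$. So the terms with $|w|\leq H$ contribute $\prec R$, and the terms with $Y/2<|w|\leq Y$ contribute $\prec(Y/H)(p/Y)=R$. We sum over dyadic $Y$.
\end{proof}

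The next lemma shows that the sub-progressions of the $P_d$ seldom coincide. It is a variant of the counting step in Burgess's method.

\begin{lemma}\label{distinct}
Let $\mathcal D\subset\F_p^\times$, and let $1\leq S\leq R$ be an integer. For $x,h\in\F_p$ let $r(x,h)$ be the number of triples $(d,j,s)\in\mathcal D\times\mathbb Z^2$ such that
$$
|j|\leq R,\qquad 1\leq s\leq S,\qquad a_d+jd=x,\qquad sd=h.
$$
Then
$$
\sum_{x,h}r(x,h)^2\prec|\mathcal D|\,RS\,(1+S/H).
$$
\end{lemma}

\begin{proof}
We count pairs of triples $(d,j,s)$ and $(d',j',s')$ giving the same $(x,h)$. Fix $d,s,s'$. Then $d'=sd/s'$ is determined, and the remaining condition is
$$
js'-j's\equiv s'd^{-1}(a_{d'}-a_d)\pmod p.
$$
The integer on the left has size at most $2RS$, so it has $O(1+S/H)$ possible values. For each value, the solutions $(j,j')$ differ by multiples of the vector $(s,s')/\gcd(s,s')$. As $S\leq R$, their number is at most $3R\gcd(s,s')/\max(s,s')$. It remains to note that
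$$
\sum_{s,s'\leq S}\frac{\gcd(s,s')}{\max(s,s')}\leq2\sum_{s\leq S}\frac1s\sum_{s'\leq s}\gcd(s,s')\leq2\sum_{s\leq S}\ \sum_{\delta\mid s}1\prec S.\qedhere
$$
\end{proof}

Our last lemma is a form of the cube root bound for concentration found in \cite{KRS} and \cite{Kn}. We include a proof, since we need it for all sizes of the set and of the progressions.

\begin{lemma}\label{load}
For every $B\subset\F_p$ with $n$ elements we have
$$
\E^*_d\,|B\cap P_d|\prec1+(n^2/H)^{1/3}+n/H.
$$
\end{lemma}

\begin{proof}
Put $M_0=40+(n^2/H)^{1/3}+n/H$. For $M_0\leq M\leq R$ let $\mathcal D$ be the set of $d$ with $M\leq|B\cap P_d|<2M$. By dyadic decomposition it suffices to show that $M|\mathcal D|/p\prec M_0$.

Set $L=\lceil20R/M\rceil$ and $S=\lfloor R/L\rfloor$. Then $L\leq R$, $L\asymp R/M$ and $S\asymp M$. Fix $d\in\mathcal D$, and define
$$
E=\{1\leq i\leq R:\ a_d+id\in B\},\qquad N(j,s)=\#\{1\leq l\leq L:\ j+ls\in E\}.
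$$
We consider the pairs $(j,s)$ with $|j|\leq R$ and $1\leq s\leq S$, of which there are at most $3RS$. Since $LS\leq R$,
$$
\sum_{j,s}N(j,s)=|E|LS\geq20RS.
$$
The pairs with $N(j,s)\geq2$ therefore contribute at least $17RS$ to this sum. If $j+ls$ and $j+l's$ are distinct elements of $E$, then $s$ divides their difference. Hence
$$
\sum_{j,s}N(j,s)^2\prec|E|LS+|E|^2L\ll RS.
$$
By Cauchy--Schwarz we get $RS\prec\#\{(j,s):N(j,s)\geq2\}$.

Let $\Omega$ be the set of $(x,h)\in\F_p^2$ such that $x+lh\in B$ for at least two values $1\leq l\leq L$. Two such values and the corresponding elements of $B$ determine $(x,h)$, so $|\Omega|\leq n^2L^2$. We sum the previous inequality over $d\in\mathcal D$, and apply Cauchy--Schwarz and Lemma \ref{distinct}:
$$
|\mathcal D|RS\prec\sum_{(x,h)\in\Omega}r(x,h)\prec nL\,\bigl(|\mathcal D|RS(1+S/H)\bigr)^{1/2}.
$$
Thus $|\mathcal D|\prec n^2RM^{-3}(1+M/H)$, and
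$$
\frac{M|\mathcal D|}p\prec\frac{n^2}{HM^2}+\frac{n^2}{H^2M}\leq2M_0.\qedhere
$$
\end{proof}

\section{Setting up the dispersion}

\subsection{Duality}
In proving Theorem \ref{main} we may take $f$ to be real. Let $a_d$ attain the maximum in the definition of $\Delta(f,R)$. Let $c_d=\pm1$ be the sign of the expression inside the absolute value. Define
$$
\nu_d=H\mathbf 1_{P_d},\qquad m=\E^*_d\,\nu_d,\qquad\mu=\E^*_d\,c_d(\nu_d-1).
$$
Then $0\leq m\leq H$, $|\mu|\leq m+1$, and
\begin{equation}\label{dual}
\Delta(f,R)=R\,\E_xf(x)\mu(x).
\end{equation}
The functions $\mu$ and $m-1$ have mean zero, and $|\widehat{\nu_d}(\xi)|\leq\omega(\xi d)/R$. Lemma \ref{divisor} and Parseval's identity give
\begin{equation}\label{second}
\max_\xi|\widehat\mu(\xi)|\prec R^{-1},\qquad\|\mu\|_2^2+\|m-1\|_2^2\prec pR^{-2}.
\end{equation}
Hence $\Delta(f,R)\prec p^{1/2}\|f\|_2$. This is the second moment bound, and it proves the theorem when $R\geq p^{5/9}$. From now on
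\begin{equation}\label{range}
p^{4/9}\leq R\leq p^{5/9}.
\end{equation}

\subsection{Removing the points of high multiplicity}
We write $\mu=g+b$, where
$$
g=\mu\,\mathbf 1_{m\leq\sqrt H},\qquad b=\mu\,\mathbf 1_{m>\sqrt H}.
$$

\begin{lemma}\label{truncation}
We have
\begin{equation}\label{trunc1}
\|b\|_1\prec R^{-1},\qquad\max_\xi|\widehat g(\xi)|\prec R^{-1},
\end{equation}
and
\begin{equation}\label{trunc2}
\|g\|_3^3\leq\E_x\,g(x)^2(1+m(x))\prec pR^{-2},\qquad\|g\|_4^4\prec p^{3/2}R^{-5/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $K\geq2$ let $B=\{x:m(x)>K\}$ and $n=n(K)=|B|$. We claim that
\begin{equation}\label{level}
n(K)\prec HK^{-1}+H^2K^{-3}.
\end{equation}
Fix $\varepsilon>0$. By Lemma \ref{load} there is $C=C(\varepsilon)$ such that
$$
Kn\leq\sum_{x\in B}m(x)=H\,\E^*_d|B\cap P_d|\leq Cp^\varepsilon\bigl(H+(Hn)^{2/3}+n\bigr).
$$
If $K\geq2Cp^\varepsilon$, the last term is absorbed on the left, and $n\ll_\varepsilon p^{3\varepsilon}(HK^{-1}+H^2K^{-3})$. If $2\leq K<2Cp^\varepsilon$, then \eqref{second} gives
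$$
n\leq p\|m-1\|_2^2\ll_\varepsilon p^\varepsilon H^2\ll_\varepsilon p^{4\varepsilon}H^2K^{-3}.
$$
This proves \eqref{level}.

For $K\geq\sqrt H$ we deduce that $Kn(K)\prec H$. Summing over dyadic $K\leq H$ yields $\|b\|_1\prec H/p=R^{-1}$. The bound for $\widehat g=\widehat\mu-\widehat b$ then follows from \eqref{second}.

For $2\leq K\leq\sqrt H$ we have instead $K^3n(K)\prec H^2$. So the points with $2<m\leq\sqrt H$ contribute $\prec H^2/p=pR^{-2}$ to $\E_xg^2(1+m)$. The points with $m\leq2$ contribute at most $3\|\mu\|_2^2\prec pR^{-2}$. The bounds for $\|g\|_3$ and $\|g\|_4$ follow because $|g|\leq1+\min(m,\sqrt H)$.
\end{proof}

Put $\sigma=\|g\|_2$. By \eqref{dual} and \eqref{trunc1},
$$
\Delta(f,R)\prec R\sigma\|f\|_2+\|f\|_\infty.
$$
Theorem \ref{main} is thus reduced to the estimate
\begin{equation}\label{target}
\sigma^2\prec p^{4/9}R^{-1}.
\end{equation}
In proving it we may suppose that
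\begin{equation}\label{large}
\sigma^2\geq p^{4/9}R^{-1}.
\end{equation}
Since $R\geq p^{4/9}$, Lemma \ref{truncation} gives $\|g\|_4^4\prec p^{5/6}R^{-1}$ and $\|b\|_1\|g\|_3^3\prec p^{5/9}R^{-2}$. Together with \eqref{large}, this shows that
\begin{equation}\label{relative}
R^{-1/2}\leq p^{-2/9}\sigma,\qquad\|g\|_4^4\prec R\sigma^4,\qquad\|b\|_1\|g\|_3^3\prec p^{-1/3}\sigma^4.
\end{equation}

\subsection{Shifting and opening the square}
Since $g\mu=g^2$, we have
$$
\sigma^2=\E^*_d\,c_d\Bigl(\frac1R\sum_{1\leq i\leq R}g(a_d+id)-\widehat g(0)\Bigr).
$$
By \eqref{trunc1} and \eqref{large}, $|\widehat g(0)|\leq\sigma^2/2$ for large $p$. Hence
\begin{equation}\label{selftest}
\sigma^2\leq\frac2R\,\E^*_d\Bigl|\sum_{1\leq i\leq R}g(a_d+id)\Bigr|.
\end{equation}
We now fix
$$
L=\lceil p^{1/9}\rceil,\qquad S=\lfloor R/L\rfloor.
$$
By \eqref{range} we have $S\asymp R/L$ and $S\leq p^{4/9}\leq H$. For $|j|\leq R$ and $1\leq s\leq S$ let
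$$
I(j,s)=\{1\leq l\leq L:\ 1\leq j+ls\leq R\},
$$
which is a set of consecutive integers. Given $1\leq i\leq R$, $1\leq l\leq L$ and $1\leq s\leq S$, the integer $j=i-ls$ satisfies $|j|\leq R$. Therefore
$$
\sum_{1\leq i\leq R}g(a_d+id)=\frac1{LS}\sum_{|j|\leq R}\ \sum_{1\leq s\leq S}\ \sum_{l\in I(j,s)}g(a_d+jd+lsd).
$$
We substitute this in \eqref{selftest} and apply Cauchy--Schwarz to the sum over the $O(pRS)$ triples $(d,j,s)$. The outcome is
\begin{equation}\label{dispersion}
\sigma^4\ll\frac1{pRSL^2}\sum_{d,j,s}\Bigl(\sum_{l\in I(j,s)}g(a_d+jd+lsd)\Bigr)^2=U+V.
\end{equation}
Here, once the square is written as a sum over $l,l'$, the quantity $U$ collects the terms with $l=l'$ and $V$ those with $l\neq l'$.

\section{Study of $U$ and $V$}

In $U$ each point of $P_d$ occurs exactly $LS$ times. So by \eqref{trunc2},
\begin{equation}\label{U}
U=\frac1{pRL}\sum_{d\neq0}\ \sum_{x\in P_d}g(x)^2\leq\frac1L\,\E_x\,g(x)^2m(x)\prec\frac p{R^2L}\leq\frac{p^{8/9}}{R^2}.
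\end{equation}

To treat $V$ we first separate $l,l'$ from $j,s$. For any set $I$ of at most $L$ consecutive integers,
$$
\mathbf 1_I(l)=\int_0^1\Bigl(\sum_{n\in I}e(-n\beta)\Bigr)e(l\beta)\,d\beta.
$$
The sum in brackets is bounded by $\min(L,\|\beta\|^{-1})$. This majorant does not depend on $I$, and its integral is $O(\log p)$. Define
$$
G_{\beta,\beta'}(x,h)=\sum_{\substack{1\leq l,l'\leq L\\ l\neq l'}}e(l\beta+l'\beta')\,g(x+lh)\,g(x+l'h),
$$
and let $r(x,h)$ be as in Lemma \ref{distinct} with $\mathcal D=\F_p^\times$. Then
$$
V\prec\frac1{pRSL^2}\ \sup_{\beta,\beta'}\ \sum_{x,h}r(x,h)\,|G_{\beta,\beta'}(x,h)|.
$$
As $S\leq H$, that lemma gives $\sum r(x,h)^2\prec pRS$. Moreover $\sum_{x,h}|G_{\beta,\beta'}(x,h)|^2\leq p^2W$, where
$$
W:=\sum_{\substack{1\leq l_1,l_2,l_3,l_4\leq L\\ l_1\neq l_2,\ l_3\neq l_4}}|\Lambda(\mathbf l)|,\qquad\Lambda(\mathbf l):=\E_x\E_h\prod_{i=1}^4g(x+l_ih).
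$$
By Cauchy--Schwarz and $S\asymp R/L$, we conclude that
\begin{equation}\label{V}
V\prec\frac{p^{1/2}W^{1/2}}{(RS)^{1/2}L^2}\ll\frac{p^{1/2}W^{1/2}}{RL^{3/2}}.
\end{equation}

\section{Study of $W$}\label{sec:W}

We shall prove that
\begin{equation}\label{W}
W\prec L^2\sigma^4.
\end{equation}
There are at most $2L^2$ quadruples with $\{l_1,l_2\}=\{l_3,l_4\}$, and for each of them $\Lambda(\mathbf l)=\sigma^4$. Since $L^2\ll p^{2/9}$, it is enough to show that
\begin{equation}\label{fourpoint}
\Lambda(\mathbf l)\prec p^{-2/9}\sigma^4
\end{equation}
whenever the $l_i$ take three or four distinct values.

\subsection{Three distinct values}
Call them $l,l',l''$, with $l$ the repeated one. By Fourier inversion,
$$
\Lambda(\mathbf l)=\sum_{\xi\in\F_p}\widehat{g^2}\bigl((l'-l'')\xi\bigr)\,\widehat g\bigl((l''-l)\xi\bigr)\,\widehat g\bigl((l-l')\xi\bigr).
$$
Cauchy--Schwarz and Parseval, followed by \eqref{trunc1} and \eqref{relative}, give
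$$
|\Lambda(\mathbf l)|\leq\|g\|_4^2\,\sigma\max_\xi|\widehat g(\xi)|\prec R^{-1/2}\sigma^3\leq p^{-2/9}\sigma^4.
$$

\subsection{Four distinct values: returning to the progressions}
Define elements of $\F_p$ by
$$
u=\frac{l_3-l_2}{l_1-l_2},\qquad v=\frac{l_4-l_2}{l_1-l_2}.
$$
Then $0,1,u,v$ are distinct. For a real function $\phi$ on $\F_p$ put
$$
T\phi(y)=\E_x\,\phi(x)\,g\bigl(ux+(1-u)y\bigr)\,g\bigl(vx+(1-v)y\bigr).
$$
Taking the first two points of the pattern as the variables $x,y$, we find that
$$
\Lambda(\mathbf l)=\E_y\,g(y)\,Tg(y)=\E_y\,g(y)\,T\mu(y)-\E_y\,g(y)\,Tb(y).
$$
By H\"older's inequality in $y$, for each fixed $x$, the last term is at most $\|b\|_1\|g\|_3^3$ in absolute value. By \eqref{relative} this is admissible in \eqref{fourpoint}. The other term is at most
$$
\sigma\|T\mu\|_2\leq\sigma\Bigl(\bigl(\E^*_d\|T\nu_d\|_2^2\bigr)^{1/2}+\|T1\|_2\Bigr).
$$
In view of the first inequality in \eqref{relative}, it now suffices to prove that
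\begin{equation}\label{key}
\E^*_d\|T\nu_d\|_2^2+\|T1\|_2^2\prec R^{-1}\sigma^4.
\end{equation}

\subsection{Fourier expansion of the kernel}
Write $g_t(z)=g(z)g(z+t)$. Opening the square gives
\begin{equation}\label{kernel}
\|T\phi\|_2^2=\E_x\E_t\,\phi(x)\phi(x+t)\,\Pi_t(x),
\end{equation}
where
$$
\Pi_t(x)=\E_y\,g_{ut}\bigl(ux+(1-u)y\bigr)\,g_{vt}\bigl(vx+(1-v)y\bigr).
$$
Expand the two factors in Fourier series, with frequencies $\xi$ and $\xi'$. The average over $y$ imposes $(1-u)\xi+(1-v)\xi'=0$. We parametrize the solutions by $\theta=u\xi+v\xi'$ and obtain
$$
\Pi_t(x)=\sum_{\theta\in\F_p}\rho(t,\theta)e_p(\theta x),\qquad
\rho(t,\theta)=\widehat{g_{ut}}\Bigl(\frac{1-v}{u-v}\,\theta\Bigr)\,\widehat{g_{vt}}\Bigl(\frac{u-1}{u-v}\,\theta\Bigr).
$$
Clearly $\rho(0,0)=\sigma^4$. Cauchy--Schwarz and Parseval yield three further bounds:
\begin{align}
\E_t\sum_\theta|\rho(t,\theta)|&\leq\E_t\|g_t\|_2^2=\sigma^4,\label{rho1}\\
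\sum_\theta|\rho(0,\theta)|&\leq\|g\|_4^4\prec R\sigma^4,\label{rho2}\\
\E_t|\rho(t,0)|&\leq\E_t|\widehat{g_t}(0)|^2=\sum_\xi|\widehat g(\xi)|^4\prec R^{-2}\sigma^2\leq R^{-1}\sigma^4.\label{rho3}
\end{align}
We used \eqref{relative} in the second line, and \eqref{trunc1} and \eqref{large} in the third. Since $\|T1\|_2^2=\E_t\,\rho(t,0)$, the bound \eqref{rho3} disposes of the second term in \eqref{key}.

\subsection{Averaging over the difference}
Take $\phi=\nu_d$ in \eqref{kernel}. Then
$$
\|T\nu_d\|_2^2=\frac1{R^2}\sum_{|k|<R}\ \sum_\theta\rho(kd,\theta)\sum_{\substack{1\leq i\leq R\\1\leq i+k\leq R}}e_p\bigl(\theta(a_d+id)\bigr).
$$
We bound the innermost sum by \eqref{geom}, which eliminates $a_d$:
$$
\E^*_d\|T\nu_d\|_2^2\leq\frac1{R^2}\sum_{|k|<R}\ \sum_\theta\E^*_d\,|\rho(kd,\theta)|\,\omega(\theta d).
$$
The right-hand side splits into four parts.
\begin{enumerate}
\item The term $k=0$, $\theta=0$ equals $R^{-1}\sigma^4$.
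\item The terms with $k=0$, $\theta\neq0$ contribute $\prec R^{-1}\sigma^4$, by \eqref{rho2} and the first part of Lemma \ref{divisor}.
\item The terms with $k\neq0$, $\theta=0$ contribute $\ll\E_t|\rho(t,0)|\prec R^{-1}\sigma^4$, by \eqref{rho3}.
\item In the terms with $k\neq0$, $\theta\neq0$ we set $t=kd$. Their sum becomes
$$
\frac1{R^2}\,\E^*_t\sum_{\theta\neq0}|\rho(t,\theta)|\sum_{0<|k|<R}\omega(\theta tk^{-1}).
$$
This is $\prec R^{-1}\sigma^4$, by \eqref{rho1} and the second part of Lemma \ref{divisor}.
\end{enumerate}
This proves \eqref{key}, and with it \eqref{fourpoint} and \eqref{W}.

\subsection{End of the proof of Theorem \ref{main}}
By \eqref{V} and \eqref{W},
$$
V\prec p^{1/2}R^{-1}L^{-1/2}\sigma^2\leq p^{4/9}R^{-1}\sigma^2.
$$
By \eqref{U} and \eqref{large}, the same bound holds for $U$. Thus \eqref{dispersion} becomes $\sigma^4\prec p^{4/9}R^{-1}\sigma^2$. This is \eqref{target}, and the theorem is proved. \qed

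\section{Proof of Corollary \ref{cor:kakeya}}

The statement is trivial for $k<p^{4/9}$, so let $k\geq p^{4/9}$. Suppose that $A$ contains a $k$-term progression with every non-zero difference. Let $f$ be the indicator function of the complement of $A$, and let $\delta$ be its mean. For each $d$ the function $f$ vanishes on some progression of length $k$ and difference $d$. Hence $\Delta(f,k)\geq k\delta$, and Theorem \ref{main} gives
$$
k\delta\prec(k\delta)^{1/2}p^{2/9}+1.
$$
Therefore $k\delta\prec p^{4/9}$, that is, $p-|A|\prec p^{13/9}k^{-1}$. \qed

\section{Proof of Corollary \ref{cor:dilates}}

If $I=\{y+1,\dots,y+R\}$ and $d=t^{-1}$, then
$$
|tA\cap I|=\sum_{1\leq i\leq R}\mathbf 1_A(yd+id).
$$
So the average over $t\in\F_p^\times$ of $\max_I\bigl||tA\cap I|-\alpha R\bigr|$ is $\Delta(\mathbf 1_A,R)$. We apply Theorem \ref{main} with $\varepsilon/10$ in place of $\varepsilon$. Since $\alpha R\geq p^{4/9+\varepsilon}$,
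$$
\Delta(\mathbf 1_A,R)\ll_\varepsilon p^{\varepsilon/10}\bigl((\alpha R)^{1/2}p^{2/9}+1\bigr)\ll p^{-2\varepsilon/5}\alpha R.
$$
Markov's inequality completes the proof. \qed

\section{Proof of Corollary \ref{cor:komlos}}

Put $P=N\log(2X)$. For $i\neq j$, the difference $x_i-x_j$ has at most $\log(2X)/\log P$ prime factors exceeding $P$. There are $\gg P/\log P$ primes in $(P,2P]$. So for one of them, say $p$, there are only $O(N)$ pairs $(i,j)$ with $x_i\equiv x_j\pmod p$. By Cauchy--Schwarz, the image $A$ of $\{x_1,\dots,x_N\}$ in $\F_p$ has $\gg N$ elements.

Let $k\geq0$ be the largest integer such that every dilate $tA$ with $t\neq0$ misses some $k$ consecutive residues. If $k\geq1$, the complement of $A$ contains a $k$-term progression with every non-zero difference. Corollary \ref{cor:kakeya} then gives $k\ll_\varepsilon p^{13/9+\varepsilon}N^{-1}$, and this bound also holds when $k=0$. By the maximality of $k$, some $tA$ meets every set of $k+1$ consecutive residues. With $\gamma=t/p$, all the gaps have length at most
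$$
\frac{k+1}p\ll_\varepsilon\frac{p^{4/9+\varepsilon}}N\ll_\varepsilon N^{-5/9+\varepsilon}(\log X)^{4/9+\varepsilon},
$$
as required. \qed

\end{document}
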